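\documentclass[11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\title[High minima of Gaussian fields]{High Minima of Gaussian Fields:
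Local Shape and the Fractional Ferrari--Spohn Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a centred Gaussian field of smoothness $H>0$ on a compact set
$K\subset\R^d$, and let $M=\min_{t\in K}X(t)$. We find the local shape of $X$
given $M>u$, as $u\to\infty$, wherever the optimal covariance-energy measure has
a positive continuous density. The excess $X-u$, rescaled by $u^{-1/(d+H)}$ in
space and by $u^{-H/(d+H)}$ in height, converges to a stationary positive field
whose law depends only on $d$ and $H$. We characterise this field as the unique
tempered Gibbs state of a fractional Gaussian field above a hard wall with an
area tilt. For $d=1$ and $H=1/2$ it is the Ferrari--Spohn diffusion. We also
obtain the joint limit of the overshoot, the location of the minimum and the
shape of the path around it. The proofs use neither the Markov property nor
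correlation inequalities. The results apply to rough fractional Brownian motion
and, in every dimension, to Mat\'ern and powered exponential fields on large
domains.
\end{abstract}

\maketitle

\section{Introduction}

Consider a centred Gaussian vector $\boldsymbol X$ with nonsingular covariance
matrix $\Sigma$, and assume that $\boldsymbol\theta=\Sigma^{-1}\boldsymbol1$ has
positive entries. Given that every coordinate exceeds $u$, the excess
$\boldsymbol X-u\boldsymbol1$ has density proportional to
\begin{equation}\label{eq:finite}
 \exp\Bigl\{-\tfrac12\boldsymbol z^{\mathsf T}\Sigma^{-1}\boldsymbol z
 -u\,\boldsymbol\theta^{\mathsf T}\boldsymbol z\Bigr\},\qquad \boldsymbol z>0.
\end{equation}
As $u\to\infty$ the quadratic term becomes negligible, and the variables
$u\theta_i(X_i-u)$ converge to independent unit exponentials; see
\cite{Hashorva2007} for the general statement.

For a continuous field $X$ on $K\subset\R^d$, the role of $\boldsymbol\theta$ is
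played by the measure of minimum covariance energy \cite{AMS}. When this measure
has a density, the quadratic term can no longer be dropped. Heuristically, if
$X$ has smoothness $H$, then a bump of width $\ell$ and height $h$ contributes
$h^2\ell^{-2H}$ to the first term of \eqref{eq:finite} and $uh\ell^d$ to the
second. Both are of order one when $\ell=u^{-1/(d+H)}$ and $h=\ell^H$. On these
scales one expects a random field with formal density
\begin{equation}\label{eq:formal}
 \exp\Bigl\{-\tfrac12\int_{\R^d}\phi\,\Lambda\phi-\int_{\R^d}\phi\Bigr\}
 \mathbf1_{\{\phi>0\}},
\end{equation}
where $\Lambda$ is the Fourier multiplier with symbol $|\xi|^{d+2H}$.

Chakrabarty and Samorodnitsky \cite{CS} posed four questions about the event
$\{M>u\}$, where $M=\min_KX$. They concern its probability, the conditional law
of the path, the overshoot $M-u$, and the location of the minimum. All four were
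answered there for a class of smooth processes whose optimal measure has finite
support. Non-smooth processes were first considered in \cite{WCS}. Hashorva and
Novikov \cite{HN} settled the last two questions for arbitrary continuous
Gaussian processes. D\k{e}bicki, Hashorva and Novikov \cite{DHN} derived exact
tail asymptotics for finite contact sets, and the order $u^{1/(1+H)}$ of the
logarithmic correction for fractional Brownian motion with $H<1/2$.

We address the second question when the optimal measure is diffuse. For $d=1$ and
$H=1/2$, formula \eqref{eq:formal} describes the diffusion of Ferrari and Spohn
\cite{FS}, which is known to be the scaling limit of area-tilted random walks
\cite{ISV}. For area-tilted lattice interfaces in higher dimensions, the order of
the height was studied in \cite{Velenik}. Existing convergence and uniqueness
proofs rely on transfer operators or on monotone couplings; see \cite{ISV,CG}.
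Transfer operators require a Markov structure. Monotone couplings require a
maximum principle for $\Lambda$, which fails unless $d=1$ and $H\leq1/2$. We are
not aware of an earlier scaling limit for a non-Markov process conditioned on a
high minimum in this regime.

We show that \eqref{eq:formal} defines exactly one tempered law for every
$d\geq1$ and $H>0$, and that this law is the universal local limit of the
conditioned field. The main tool is an exchange of two independent samples
through a slowly varying convex combination. The exchange preserves the wall and
the total area. On a region of size $L$ it increases the quadratic energy by at
most $O(L^{-2H})$, and a four-function form of the Pr\'ekopa--Leindler
inequality turns this estimate into uniqueness. The idea of deriving uniqueness
of interface measures from convexity goes back to \cite{FunakiSpohn}; see also
\cite{Sheffield}. The height of the conditioned field is controlled by a blow-up
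argument of the kind used for obstacle problems.

Organisation of the paper: Section~2 defines the limit field and contains the
main results and the examples. The proofs are in Section~3. The appendix proves
the four-function inequality and checks our assumption on the covariance.

\section{Main results}

Fix $d\geq1$ and $H>0$, and put $\beta=d+2H$. We write $\cD=C_c^\infty(\R^d)$,
$\langle f,g\rangle=\int fg$, and $B_r=B(0,r)$ for open balls. For $e\in\cD$ the
function $\Lambda e$ is smooth and $O(|x|^{-d-\beta})$ at infinity. Adding $e$ to
$\phi$ decreases the exponent in \eqref{eq:formal} by
\[
 \Delta_e(\phi)=\langle\Lambda e,\phi\rangle+\tfrac12\langle\Lambda e,e\rangle+\int e.
\]
A continuous random field $\Phi$ on $\R^d$ is called \emph{tempered} if
$\sup_x\Ee\{\sup_{B(x,1)}\Phi^2\}<\infty$.

\begin{definition}
A tempered, strictly positive field $\Phi$ is a \emph{Ferrari--Spohn field of
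index $H$} if, for every $e\in\cD$ and every measurable $F\geq0$,
\begin{equation}\label{eq:gibbs}
 \Ee\{F(\Phi);\,\Phi-e>0\}
 =\Ee\bigl\{F(\Phi+e)\exp(-\Delta_e(\Phi));\,\Phi+e>0\bigr\}.
\end{equation}
\end{definition}

Our first result gives a meaning to \eqref{eq:formal}.

\begin{theorem}\label{thm:field}
For every $d\geq1$ and $H>0$ a Ferrari--Spohn field of index $H$ exists and is
unique in law. It is stationary and isotropic, and its tail $\sigma$-field is
trivial. In particular, it is mixing.
\end{theorem}

Now let $X$ be a centred Gaussian field with continuous paths on a compact set
$K\subset\R^d$, with covariance $R$ and reproducing kernel Hilbert space $\cH$.
Let $W$ be the isometry from $\cH$ to the Gaussian space of $X$, so that
$\Ee\{W(h)X(t)\}=h(t)$. Let $M=\min_KX$, and let $T$ be a minimizer chosen as a
Borel function of the path. For a measure $\mu$ on $K$ put
$k_\mu=\int R(\cdot,t)\,\mu(dt)$. Let $\sigma_*^2$ be the minimum of
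$\int k_\mu\,d\mu$ over probability measures; a minimizer $\nu$ is called
optimal.

Suppose that $\sigma_*^2>0$. We use the following results of
\cite[Theorems~2.1, 2.3, 3.1 and Lemma~2.2]{HN}. One has $\Pp\{M>u\}>0$ for all
$u$, and $k_\nu\geq\sigma_*^2$ on $K$ with equality on $\supp\nu$. Given $M>u$,
the overshoot $u(M-u)$ converges in law to $\sigma_*^2\xi_1$, where $\xi_1$ is a
unit exponential variable. Finally, every weak limit point $\mu$ of the
conditional law of $T$ satisfies $k_\mu=k_\nu$.

A real even function $a\in C^\infty(\R^d)$ is an \emph{admissible symbol} if, for
some $\kappa>0$ and all multi-indices $\alpha$,
\[
 |\partial^\alpha a(\xi)|\leq C_\alpha(1+|\xi|)^{\beta-|\alpha|},\qquad
 \lim_{|\xi|\to\infty}|\xi|^{-\beta}a(\xi)=\kappa^{-2}.
\]
We write $A=a(D)$ for the corresponding Fourier multiplier. Our assumptions
refer to an open subset $U$ of $\R^d$ contained in $K$.

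\begin{itemize}
\item[\textbf{A1.}] There is an admissible symbol with the following property.
For each compact $U_0\subset U$ there is a constant $C$ such that every
$e\in\cD$ supported in $U_0$ belongs to $\cH$ and satisfies
\[
 \Var\Bigl(W(e)-\int_KX(t)Ae(t)\,dt\Bigr)\leq C\|e\|_{L^1}^2.
\]
\item[\textbf{A2.}] We have $\sigma_*^2>0$, and an optimal measure $\nu$ has a
continuous, strictly positive density $\rho$ on $U$.
\end{itemize}
Assumption A1 says that $A$ is a local inverse of the covariance. It is verified
for the standard models in Lemma~\ref{lem:A1}. No structure is imposed on $\nu$
outside $U$. For $t\in U$ define
\[
 \ell_u(t)=\Bigl(\frac{\kappa\rho(t)u}{\sigma_*^2}\Bigr)^{-1/(d+H)},\qquad
 \phi_{u,t}(x)=\frac{X(t+\ell_u(t)x)-u}{\kappa\,\ell_u(t)^H}.
\]
These fields are defined on balls which exhaust $\R^d$. Their convergence is
understood in $C(\R^d)$ with the locally uniform topology. Accordingly, a
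\emph{test functional} is a bounded continuous functional which depends on the
restriction to some ball only.

\begin{theorem}\label{thm:local}
Assume {\rm A1} and {\rm A2}, and let $t_1,\ldots,t_k\in U$ be distinct. Then, as
$u\to\infty$,
\[
 \mathcal L\bigl(\phi_{u,t_1},\ldots,\phi_{u,t_k},\,u(M-u)\bigm|M>u\bigr)
 \Longrightarrow\mathcal L\bigl(\Phi_1,\ldots,\Phi_k,\,\sigma_*^2\xi_1\bigr),
\]
where the components on the right are independent and each $\Phi_j$ is a
Ferrari--Spohn field of index $H$. The same holds if each $t_j$ is replaced by
points $t_j(u)\to t_j$.
\end{theorem}

The next theorem adds the shape of the path at its minimum to the two limits of
\cite{HN}. On $\{T\in U\}$ put
\[
 \Psi_u(x)=\frac{X(T+\ell_u(T)x)-M}{\kappa\,\ell_u(T)^H}.
\]

\begin{theorem}\label{thm:minimum}
There is a continuous random field $\Phi^\circ$, positive except for
$\Phi^\circ(0)=0$, whose law depends only on $d$ and $H$ and which has the
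following property. Under {\rm A1} and {\rm A2}, for all $p\in C_c(U)$, all
bounded continuous $g$ and all test functionals $G$,
\[
 \lim_{u\to\infty}\Ee\bigl\{p(T)\,g(u(M-u))\,G(\Psi_u)\bigm|M>u\bigr\}
 =\int p\,d\nu\;\Ee\{g(\sigma_*^2\xi_1)\}\;\Ee\{G(\Phi^\circ)\}.
\]
\end{theorem}

The field $\Phi^\circ$ is a Palm version of $\Phi$ at a contact with the wall.
Its law is given in \eqref{eq:palm}.

For stationary fields, A2 holds automatically away from the boundary of $K$. We
write $\widehat R(\xi)=\int R(0,t)e^{-i\xi\cdot t}dt$.

\begin{proposition}\label{prop:bulk}
Let $X$ be stationary on $\R^d$ with $\widehat R=1/a$, where $a>0$ is an
admissible symbol. There is $r_0=r_0(a)$ such that, for every compact $K$, the
optimal measure has a smooth positive density on
$U=\{t:\dist(t,\R^d\setminus K)>r_0\}$. Consequently, {\rm A1} and {\rm A2} hold
on $U$.
\end{proposition}

\begin{remark}
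Our results do not cover boundary points of $\supp\nu$, and they give no rate of
convergence. Apart from the Brownian case below, we have no closed formula for
the marginals of $\Phi$.
\end{remark}

\begin{example}[Ornstein--Uhlenbeck process]
Let $d=1$ and $H=1/2$, so that $\Lambda=-d^2/dx^2$. Let $-z_1$ be the largest zero
of the Airy function and put $\varphi(y)=\mathrm{Ai}(2^{1/3}y-z_1)$. The
stationary Ferrari--Spohn diffusion has generator
$\frac12\partial_y^2+(\varphi'/\varphi)\partial_y$ and marginal density
proportional to $\varphi^2$. Given its values outside an interval, it is a
Brownian bridge weighted by $e^{-\int\phi}\mathbf1_{\{\phi>0\}}$. The
Cameron--Martin formula gives \eqref{eq:gibbs}, so this diffusion is the field of
Theorem~\ref{thm:field}. For $R(s,t)=e^{-\lambda|t-s|}$ on an interval we have
$\kappa^2=2\lambda$, and $\rho/\sigma_*^2=\lambda/2$ by \cite[Example~2.6]{HN}.
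Hence at every interior point $t$, given $M>u$,
\[
 (u/4)^{1/3}\bigl(X(t+2^{1/3}\lambda^{-1}u^{-2/3}\,\cdot\,)-u\bigr)\Longrightarrow\Phi.
\]
\end{example}

\begin{example}[Fractional Brownian motion]
Let $X=B_H$ with $H<1/2$ on a compact interval $K\subset(0,\infty)$, and let $U$
be the interior of $K$. Then A1 holds with $\kappa^2=\Gamma(2H+1)\sin(\pi H)$. By
\cite[Example~2.7 and Lemma~A.2]{HN}, the optimal measure has an explicit
positive continuous density on $U$, and $\nu(U)=1$. Thus Theorem~\ref{thm:local}
applies at every interior point. Moreover, given $M>u$, the triple
$(u(M-u),T,\Psi_u)$ converges in law to
$\mathcal L(\sigma_*^2\xi_1)\otimes\nu\otimes\mathcal L(\Phi^\circ)$.
\end{example}

\begin{example}[Mat\'ern and powered exponential fields]\label{ex:matern}
The Mat\'ern field of any smoothness $H>0$ has
$a(\xi)=\kappa^{-2}(\lambda^2+|\xi|^2)^{\beta/2}$ with $\lambda>0$. For
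$R(s,t)=\exp(-|t-s|^{2H})$ with $0<H<1$, the function $\widehat R$ is a multiple
of an isotropic stable density. It is positive and asymptotic to
$c|\xi|^{-\beta}$, and its derivatives of order $j$ are $O(|\xi|^{-\beta-j})$.
Hence $1/\widehat R$ is admissible. By Proposition~\ref{prop:bulk}, both theorems
hold for these fields in every dimension and for every compact $K$, at distance
more than $r_0$ from the complement of $K$.
\end{example}

\section{Proofs}

Replacing $X$ by $X/\kappa$, we assume that $\kappa=1$. We denote by
$\|\cdot\|_+$ and $\|\cdot\|_-$ the norms of the $L^2$-Sobolev spaces of orders
$\beta/2$ and $-\beta/2$, and we put $[g]^2=\int\bar g\,\Lambda g$. Since
$\beta>d$, we have $\|g\|_\infty\leq C\|g\|_+$.

We use the standard kernel estimates of \cite[Chapter~VI, \S4]{Stein}. Away from
the origin, the convolution kernel of a multiplier with a smooth symbol of finite
order is smooth and decays rapidly with all its derivatives. The bounds depend
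only on the constants in the symbol estimates. The kernel $\mathsf k$ of $A$ also
satisfies $|\mathsf k(x)|\leq C|x|^{-d-\beta}$ for $x\neq0$.

\subsection{A weighted energy inequality}

For $L\geq1$ and $I\subset\{1,\ldots,d\}$ put
\[
 \omega_{L,I}(x)=\prod_{j\in I}(1+ix_j/L)^{-1},\qquad
 \omega_L=\omega_{L,\{1,\ldots,d\}},\qquad
 \varpi_L=|\omega_L|^2,\qquad \varpi=\varpi_1 .
\]
Note that $\int\varpi_L=(\pi L)^d$, so a tempered field belongs to $L^2(\varpi)$
almost surely. For a symbol $b\in C^d$ with polynomially bounded derivatives, we
have $b(D)(ix_jg)=ix_jb(D)g+(\partial_jb)(D)g$. Applying this once in each
variable gives
\begin{equation}\label{eq:leibniz}
 \omega_L\,b(D)(g/\omega_L)=\sum_I L^{-|I|}\,\omega_{L,I}\,(\partial_Ib)(D)g,
 \qquad\partial_I=\prod_{j\in I}\partial_j .
\end{equation}
Multiplication by $\omega_{L,I}$ or by its conjugate is bounded on each Sobolev
space, uniformly in $L\geq1$.

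Fix an even probability density $j\in\cD$ supported in $B_1$. For
$0<\delta\leq1$ let $J$ denote convolution with
$j_\delta=\delta^{-d}j(\cdot/\delta)$. Let $\mathcal S_0$ be the set of real
Schwartz functions whose Fourier transform vanishes near the origin.

\begin{lemma}\label{lem:energy}
There are $c_0\in(0,1/2]$ and $C$, depending only on $d$ and $H$, with the
following properties. Put $\chi=c_0\varpi_L$ and $P=J\chi J$. The quadratic form
$\cQ(w)=\langle\Lambda Pw,w-Pw\rangle$ is continuous on $L^2(\varpi)$, and
\begin{equation}\label{eq:energy1}
 \langle\Lambda Pw,w\rangle\geq\cQ(w)\geq-CL^{-\beta}\int\varpi_Lw^2 .
\end{equation}
Moreover, for each $f\in\mathcal S_0$ there are $c_f>0$ and functions
$V=V_{L,\delta}\geq0$, each bounded by a multiple of $\varpi$, such that
\begin{equation}\label{eq:energy2}
 \cQ(w)\geq c_f\langle f,w\rangle^2-\int Vw^2,\qquad
 \lim_{L\to\infty,\,\delta\to0}\int V=0 .
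\end{equation}
\end{lemma}

\begin{proof}
We have $\varpi(x)^{-1/2}\leq C\varpi(y)^{-1/2}(1+|x-y|)^d$. Since $\beta>d$, both
$j_\delta$ and $\Lambda j_\delta$ are integrable against $(1+|x|)^d$. Therefore,
for fixed $L$ and $\delta$, the operators
\begin{equation}\label{eq:bounded}
 \chi^{1/2}J:L^2(\varpi)\to L^2,\qquad
 J\chi^{1/2},\ \Lambda J\chi^{1/2}:L^2\to L^2(1/\varpi)
\end{equation}
are bounded. Thus every term in the lemma is continuous on $L^2(\varpi)$, and we
may take $w\in\cD$.

Let first $L=1$, $v\in\cD$ and $g=\omega_1v$. Then
$\langle\Lambda(\varpi v),v\rangle=\int\bar g\,\omega_1\Lambda(g/\omega_1)$. Apply
\eqref{eq:leibniz} to $b(\xi)=|\xi|^\beta$, which is of class $C^d$. The term
$I=\emptyset$ gives $[g]^2$. For the other terms
$|\partial_Ib(\xi)|\leq C(1+|\xi|)^{\beta-1}$, so their sum is bounded in modulus
by
\[
 C\|g\|_+\|g\|_{H^{\beta/2-1}}\leq\tfrac12[g]^2+C\|g\|_2^2 .
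\]
Also $[\varpi v]^2=[\bar\omega_1g]^2\leq C_1([g]^2+\|g\|_2^2)$. Choose $c_0$ with
$c_0C_1\leq1/4$. By scaling we obtain, for every $L$,
\[
 \langle\Lambda(\chi v),v\rangle-[\chi v]^2
 \geq\tfrac{c_0}4[\omega_Lv]^2-CL^{-\beta}\int\varpi_Lv^2 .
\]
Now take $v=Jw$. Then $\langle\Lambda Pw,w\rangle=\langle\Lambda(\chi v),v\rangle$,
and $0\leq[Pw]^2\leq[\chi v]^2$ because $|\widehat{j_\delta}|\leq1$. Moreover
$\int\varpi_Lv^2\leq C\int\varpi_Lw^2$. Hence
\[
 \cQ(w)\geq\tfrac{c_0}4[\omega_LJw]^2-CL^{-\beta}\int\varpi_Lw^2,
\]
and \eqref{eq:energy1} follows. For $f\in\mathcal S_0$ we have
$|\langle f,g\rangle|\leq C_f[g]$, so
\[
 \langle f,w\rangle^2\leq2C_f^2[\omega_LJw]^2
 +2\|f-J(\omega_Lf)\|_{L^2(1/\varpi)}^2\int\varpi w^2 .
\]
The last norm tends to zero as $L\to\infty$ and $\delta\to0$, and
$L^{-\beta}\int\varpi_L=\pi^dL^{-2H}\to0$. This proves \eqref{eq:energy2}.
\end{proof}

\subsection{Uniqueness of the limit field}\label{sec:unique}

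We first record three properties of a Ferrari--Spohn field $\Phi$.

Take $F=1$ in \eqref{eq:gibbs} and replace $e$ by $\eps e$, where $e\geq0$ equals
one on a given ball $B$. For $\eps\leq1$ we get
$\Pp\{\Phi>\eps e\}\geq1-\Ee\{\Delta_{\eps e}(\Phi)\}\geq1-C\eps$. Thus
\begin{equation}\label{eq:smallmin}
 \Pp\{\inf\nolimits_B\Phi<\eps\}\leq C\eps,
\end{equation}
where $C$ depends on the radius of $B$ but not on its centre.

Next let $e=-\eps e_0(\cdot/L)$, where $e_0\in\cD$ is nonzero and
$0\leq e_0\leq1$. By \eqref{eq:gibbs},
$\Ee\{\exp(-\Delta_e(\Phi));\inf\Phi>\eps\}\leq1$. On the other hand,
$\Delta_e(\Phi)+\eps L^d\int e_0$ is $O(L^{d-\beta})$ in $L^1(\Pp)$. Letting
$L\to\infty$ yields
\begin{equation}\label{eq:inf}
 \inf_{\R^d}\Phi=0\quad\text{almost surely}.
\end{equation}

Finally, let $\mathcal V\subset\cD$ be a finite-dimensional subspace. For $\phi>0$
and $v\in\mathcal V$ put
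\[
 q_\phi(v)=\exp(-\Delta_v(\phi))\mathbf1_{\{\phi+v>0\}},\qquad
 N(\phi)=\int_{\mathcal V}q_\phi(v)\,dv\in(0,\infty).
\]
The identity $\Delta_{v+v'}(\phi)=\Delta_v(\phi)+\Delta_{v'}(\phi+v)$ gives
$N(\phi+v)=\exp(\Delta_v(\phi))N(\phi)$ whenever $\phi+v>0$. Apply
\eqref{eq:gibbs} with $e=v$ to $F\exp(-\Delta_{-v})/N$. This gives
$\Ee\{F(\Phi)q_\Phi(-v)/N(\Phi)\}=\Ee\{F(\Phi+v)q_\Phi(v)/N(\Phi)\}$. Integrating
over $v$, we obtain
\begin{equation}\label{eq:resample}
 \Ee\{F(\Phi)\}
 =\Ee\Bigl\{\frac1{N(\Phi)}\int_{\mathcal V}F(\Phi+v)q_\Phi(v)\,dv\Bigr\}.
\end{equation}

\begin{proof}[Proof of uniqueness in Theorem~\ref{thm:field}]
Let $\Phi$ and $\Phi'$ be Ferrari--Spohn fields of index $H$. Fix
$f\in\mathcal S_0$ and $\lambda>0$, and let $F(\phi)$ be $\cos\langle f,\phi\rangle$
or $\sin\langle f,\phi\rangle$. Let $\eps\in(0,1/2)$. Choose $L$ so large that
$\int V\leq\eps$ in \eqref{eq:energy2} for all small $\delta$.

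\emph{Step 1: paths which can be exchanged.} For $r\leq1$ let $E_r$ be the set of
positive paths such that
\[
 \phi(x)>\sup_{B(x,r)}\chi\cdot\sup_{B(x,r)}\phi\qquad\text{for all }x\in\R^d .
\]
If this inequality fails at a point of $B(z,\sqrt d)$, where $z\in\mathbb Z^d$,
then $\inf_{B(z,\sqrt d)}\phi\leq C\varpi_L(z)\sup_{B(z,\sqrt d+1)}\phi$. We
distinguish whether or not the infimum is below $\varpi_L(z)^{2/3}$. By
\eqref{eq:smallmin} and Chebyshev's inequality, the probability of such a failure
is at most $C\varpi_L(z)^{2/3}$. This bound is summable over $z$ and does not
depend on $r$. On any fixed ball the inequality holds for small $r$, because the
path is positive and continuous and $\chi\leq1/2$. Hence
$\Pp\{\Phi\in E_r\}\to1$ as $r\to0$, and likewise for $\Phi'$.

Fix a small $\delta$ and a compact set $\mathcal C\subset L^2(\varpi)$ such that
$E=E_{3\delta}\cap\mathcal C$ has probability at least $1-\eps$ for both fields.

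\emph{Step 2: a finite-rank exchange.} Let $\Pi_n$ be the orthogonal projection of
$L^2$ onto the functions which vanish outside $[-n,n]^d$ and are constant on
dyadic cubes of side $2^{-n}$. Put
\[
 P_n=J\chi^{1/2}\Pi_n\chi^{1/2}J,\qquad
 \cQ_n(w)=\langle\Lambda P_nw,w-P_nw\rangle .
\]
The operator $P_n$ is a positive semidefinite contraction of $L^2$ of finite rank,
with a nonnegative kernel in $C_c^\infty(\R^{2d})$. Thus
$P_n\phi=\sum_ip_i\langle\phi,e_i\rangle e_i$ with $p_i\in[0,1]$ and orthonormal
$e_i\in\cD$. By \eqref{eq:bounded} and the strong convergence of $\Pi_n$ to the
identity, $\cQ_n\to\cQ$ uniformly on $\mathcal C-\mathcal C$. Fix $n$ such that
$|\cQ_n-\cQ|\leq\eps$ on this set and $\sqrt d\,2^{-n}<\delta$. Then
$0\leq P_n\phi<\phi$ for all $\phi\in E$.

For $\phi,\psi\in E$ and $w=\phi-\psi$, the exchanged paths
\[
 \phi-P_nw\geq\phi-P_n\phi,\qquad \psi+P_nw\geq\psi-P_n\psi
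\]
are therefore positive. The area terms cancel, so that
\begin{equation}\label{eq:gain}
 -\Delta_{-P_nw}(\phi)-\Delta_{P_nw}(\psi)=\cQ_n(w).
\end{equation}
Define
\[
 F_1(\phi)=\lambda F(\phi)-2\int V\phi^2,\qquad
 F_2(\psi)=-\lambda F(\psi)-2\int V\psi^2-\frac{\lambda^2}{4c_f}-\eps .
\]
Since $\lambda(F(\phi)-F(\psi))\leq c_f\langle f,w\rangle^2+\lambda^2/(4c_f)$,
inequality \eqref{eq:energy2} gives
\begin{equation}\label{eq:dominate}
 F_1(\phi)+F_2(\psi)\leq\cQ_n(\phi-\psi),\qquad\phi,\psi\in E.
\end{equation}

\emph{Step 3: the four-function inequality.} Let $\mathcal V$ be the span of the
$e_i$, and fix positive paths $\phi_0,\psi_0\in L^2(\varpi)$. Parametrise
$\phi\in\phi_0+\mathcal V$ by $x_i=\langle\phi,e_i\rangle$ and
$\psi\in\psi_0+\mathcal V$ by $y_i=\langle\psi,e_i\rangle$. The exchanged paths
have coordinates $x_i-p_i(x_i-y_i)$ and $y_i+p_i(x_i-y_i)$. Let $f_3$ and $f_4$ be
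the probability densities $q_{\phi_0}/N(\phi_0)$ and $q_{\psi_0}/N(\psi_0)$,
written in these coordinates. Put $f_1=f_3e^{F_1}\mathbf1_E$ and
$f_2=f_4e^{F_2}\mathbf1_E$. By \eqref{eq:gain} and \eqref{eq:dominate}, the
hypothesis of Lemma~\ref{lem:four} holds. Hence $\int f_1\int f_2\leq1$.
Averaging over $\phi_0$ and $\psi_0$ by means of \eqref{eq:resample}, we find
\[
 \Ee\{e^{F_1(\Phi)};\Phi\in E\}\;\Ee\{e^{F_2(\Phi')};\Phi'\in E\}\leq1 .
\]
Apply Jensen's inequality conditionally on $E$. Since $F$ is bounded, both fields
are tempered and $\int V\leq\eps$, this gives
\[
 \lambda\bigl(\Ee\{F(\Phi)\}-\Ee\{F(\Phi')\}\bigr)
 \leq\frac{\lambda^2}{4c_f}+C(1+\lambda)\eps ,
\]
with $C$ independent of $\eps$. Let $\eps\to0$, divide by $\lambda$, and let
$\lambda\to0$. By symmetry, $\Ee\{F(\Phi)\}=\Ee\{F(\Phi')\}$.

\emph{Step 4: conclusion.} The set $\mathcal S_0$ is $L^1$-dense among the real
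integrable functions with integral zero, and
$\Ee\{|\langle f,\Phi\rangle|\}\leq C\|f\|_1$. So $\langle f,\Phi\rangle$ and
$\langle f,\Phi'\rangle$ have the same law whenever $\int f=0$. By continuity of
the paths, $\Phi-\Phi(0)$ and $\Phi'-\Phi'(0)$ have the same law. By
\eqref{eq:inf}, each field is recovered from its increments by subtracting their
infimum. Hence $\Phi$ and $\Phi'$ have the same law.
\end{proof}

The defining properties are preserved by Euclidean motions, so $\Phi$ is
stationary and isotropic. They are also preserved by conditioning on a tail event
of positive probability, since such an event is invariant under
$\phi\mapsto\phi+e$. Uniqueness therefore implies tail triviality, and mixing
follows by backward martingale convergence. Existence is obtained at the end of
Section~\ref{sec:conditioned}.

\subsection{Compactness and a Liouville lemma}

Let $r_n\to0$ and let $A_n$ be the multiplier with symbol
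$a_n(\xi)=r_n^\beta a(\xi/r_n)$. We have $|a_n(\xi)|\leq C(1+|\xi|)^\beta$ and
$a_n(\xi)\to|\xi|^\beta$, so $A_ne\to\Lambda e$ uniformly for each $e\in\cD$. The
kernel of $A_n$ is bounded by $C|x|^{-d-\beta}$ away from the origin, and hence
\begin{equation}\label{eq:tails}
 |A_ne(x)|\leq C_e(1+|x|)^{-d-\beta}.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\phi_n$ be bounded measurable random functions on $\R^d$ which are continuous
on any given ball for all large $n$. Suppose that for each $p\geq1$ there is a
constant $C_p$ such that the following conditions hold.
\begin{itemize}
\item[(i)] $\|\phi_n(x)\|_{L^p(\Pp)}\leq C_p(1+v_n(x))$, where $v_n\geq0$ tends to
zero locally uniformly and $\int v_n(x)(1+|x|)^{-d-\beta}dx\to0$.
\item[(ii)] For each $z$ and all $n\geq n(z)$ there is a deterministic positive
linear functional $\eta_n$ on $C_c^\infty(B(z,5))$ such that
$\|\langle A_ne,\phi_n\rangle-\eta_n(e)\|_{L^p(\Pp)}\leq C_p\|e\|_+$.
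\end{itemize}
Then $(\phi_n)$ is tight and every limit point $\Phi$ is tempered. Along a
convergent subsequence,
$\langle A_ne,\phi_n\rangle\Rightarrow\langle\Lambda e,\Phi\rangle$ jointly with
$\phi_n\Rightarrow\Phi$, for each $e\in\cD$.
\end{lemma}

\begin{proof}
We work near $z=0$. For $n$ large enough, depending on $z$, the constants below do
not depend on $z$.

Fix a nonnegative $e_0\in C_c^\infty(B_5)$ with $e_0=1$ on $B_4$. By (i), (ii) and
\eqref{eq:tails}, we have $\eta_n(e_0)\leq C$. Positivity then gives
$|\eta_n(e)|\leq C\|e\|_\infty\leq C\|e\|_+$ for $e\in C_c^\infty(B_4)$. For such
$e$ we also have $|A_ne(x)|\leq C\|e\|_1|x|^{-d-\beta}$ outside $B_6$. With
$\tilde\phi_n=\phi_n\mathbf1_{B_6}$, it follows that
\begin{equation}\label{eq:weakbound}
 \|\langle A_ne,\tilde\phi_n\rangle\|_{L^p(\Pp)}\leq C\|e\|_+,
 \qquad e\in C_c^\infty(B_4).
\end{equation}

Let $\vartheta\in\cD$ be even and equal to one on $B_1$. For large $n$ the symbols
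$b_n=(1-\vartheta)/a_n$ satisfy
$|\partial^\alpha b_n(\xi)|\leq C_\alpha(1+|\xi|)^{-\beta-|\alpha|}$, uniformly in
$n$. Let $\zeta\in C_c^\infty(B_4)$ equal one on $B_3$. Given
$\psi\in C_c^\infty(B_2)$, put $e=\zeta\,b_n(D)\psi$. Then $\|e\|_+\leq C\|\psi\|_-$
and
\[
 \psi-A_ne=\vartheta(D)\psi+A_n\bigl((1-\zeta)b_n(D)\psi\bigr).
\]
The supports of $1-\zeta$ and $\psi$ are at distance at least one. By the kernel
estimates, every Sobolev norm of $(1-\zeta)b_n(D)\psi$ is at most a constant times
$\|\psi\|_-$. Thus $\|\psi-A_ne\|_2\leq C\|\psi\|_-$. Together with (i) and
\eqref{eq:weakbound}, this gives
$\|\langle\psi,\phi_n\rangle\|_{L^p(\Pp)}\leq C\|\psi\|_-$. Letting $\psi$
approximate a difference of two point masses, we obtain
\[
 \|\phi_n(x)-\phi_n(y)\|_{L^p(\Pp)}\leq C|x-y|^\gamma,\qquad
 x,y\in B_2,\quad\gamma=\min\{H/2,1\}.
\]
Kolmogorov's criterion with large $p$ yields tightness and
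$\Ee\{\sup_{B_1}\phi_n^2\}\leq C$. So every limit point is tempered. Finally, by
(i) and \eqref{eq:tails}, the contribution of $\{|x|>r\}$ to
$\langle A_ne,\phi_n\rangle$ is $O(r^{-\beta})+o(1)$ in $L^1(\Pp)$. This proves the
last assertion.
\end{proof}

\begin{lemma}\label{lem:liouville}
Let $\Phi\geq0$ be tempered. Suppose that, almost surely, the distribution
$\eta=\Lambda\Phi+1$ is a nonnegative measure with $\eta\{\Phi>0\}=0$. Then
$\Phi=0$ almost surely.
\end{lemma}

\begin{proof}
Multiply the identity $(\Lambda j_\delta)*\Phi+1=j_\delta*\eta$ by $\chi J\Phi$
and integrate. By \eqref{eq:energy1},
\[
 \int\chi J\Phi\leq\int P\Phi\,d\eta+CL^{-\beta}\int\varpi_L\Phi^2 .
\]
Testing $\eta$ against a bump function shows that
$\sup_z\Ee\{\eta(B(z,\sqrt d))^2\}<\infty$. Hence the sum
\[
 \sum_{z\in\mathbb Z^d}\varpi_L(z)\,\eta(B(z,\sqrt d))\sup_{B(z,\sqrt d+2)}\Phi
\]
has finite mean. By dominated convergence,
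$\int P\Phi\,d\eta\to\int\chi\Phi\,d\eta=0$ almost surely as $\delta\to0$.
Consequently $\Ee\{\int\varpi_L\Phi\}\leq CL^{d-\beta}$. As $L\to\infty$, the right
side tends to zero while $\varpi_L\uparrow1$.
\end{proof}

The following observation selects the centre of a blow-up.

\begin{lemma}\label{lem:select}
Let $U_0\subset K_0$ be nonempty compact sets, and let $g_n\geq0$ be continuous on
$K_0$ with $0<\max g_n\to0$. There are $t_n\in K_0$ and $\eps_n\to0$ such that
$\dist(t_n,U_0)\to0$, $g_n(t_n)\geq\max_{U_0}g_n$ and
\[
 g_n(t)\leq(1+2^\beta)g_n(t_n)+\eps_n|t-t_n|^{\beta+1},\qquad t\in K_0 .
\]
\end{lemma}

\begin{proof}
Put $s_n=(\max g_n)^{1/2}$ and let $t_n$ maximise
$g_n-s_n\dist(\cdot,U_0)^{\beta+1}$. The maximum is at least
$\max_{U_0}g_n\geq0$, so $s_n\dist(t_n,U_0)^{\beta+1}\leq g_n(t_n)\leq s_n^2$. This
gives the first two assertions. The last one holds with $\eps_n=2^\beta s_n$,
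because
$\dist(t,U_0)^{\beta+1}\leq2^\beta\bigl(\dist(t_n,U_0)^{\beta+1}+|t-t_n|^{\beta+1}\bigr)$.
\end{proof}

\subsection{The optimal measure away from the boundary}

\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
Since $\widehat R>0$, we have $\sigma_*^2>0$. Put $\mu=\nu/\sigma_*^2$ and
$g=k_\mu-1$, regarded as a function on $\R^d$. Then $\|k_\mu\|_+<\infty$ and
\[
 Ag=\mu-a(0),\qquad g\geq0\text{ on }K,\qquad g=0\text{ on }\supp\mu .
\]
We have $a(\xi)\geq c(1+|\xi|)^\beta$. By \eqref{eq:leibniz}, we can fix $L$ so
large that
$\operatorname{Re}\int\bar G\,\omega_LA(G/\omega_L)\geq c'\|G\|_+^2$ whenever
$\|G\|_+<\infty$. The same holds for every translate
$\omega=\omega_L(\cdot-x_0)$. Taking $G=\omega g$, we get
\[
 c'\|G\|_+^2\leq-a(0)\int|\omega|^2g
 \leq a(0)\|G\|_2\Bigl(\int_{\R^d\setminus K}|\omega|^2\Bigr)^{1/2}.
\]
Therefore, with $C$ independent of $K$ and $x_0$,
\begin{equation}\label{eq:gsmall}
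 g(x_0)^2\leq C\int_{\R^d\setminus K}\varpi_L(x-x_0)\,dx .
\end{equation}

By translation invariance it suffices to prove the following. For any compact
sets $K_n\supset B_n$, the corresponding measures $\mu_n$ have smooth positive
densities on $B_{1/2}$ for all large $n$. By \eqref{eq:gsmall}, the functions
$g_n$ are uniformly bounded and tend to zero locally uniformly.

We claim that $g_n=0$ on $B_1$ for large $n$. Otherwise, pass to a subsequence and
apply Lemma~\ref{lem:select} with $U_0=\overline B_1$ and $K_0=\overline B_3$.
Define $r_n\to0$ by $a(0)r_n^\beta=g_n(t_n)$, and put
$\phi_n(x)=g_n(t_n+r_nx)/g_n(t_n)$. Then $\phi_n(0)=1$, and $A_n\phi_n+1$ is a
nonnegative measure carried by $\{\phi_n=0\}$. In particular, condition (ii) of
Lemma~\ref{lem:compact} holds. Condition (i) holds with
\[
 v_n(x)=\eps_nr_n|x|^{\beta+1}\mathbf1_{\{|x|\leq6/r_n\}}
 +|\phi_n(x)|\mathbf1_{\{|t_n+r_nx|>3\}} .
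\]
Indeed, the weighted integral of the first term is $O(\eps_n)$. That of the second
is at most $C\int_{|t|>3}|g_n(t)||t|^{-d-\beta}dt$, which tends to zero. A locally
uniform limit point $\Phi$ of $(\phi_n)$ satisfies the assumptions of
Lemma~\ref{lem:liouville} and has $\Phi(0)=1$. This contradiction proves the
claim.

It follows that $\mu_n$ has density
$a(0)+\int_{|y|\geq1}\mathsf k(t-y)g_n(y)\,dy$ on $B_{1/2}$. This density is smooth
and tends to $a(0)>0$ uniformly. Assumption A1 follows from Lemma~\ref{lem:A1}.
\end{proof}

\subsection{The conditioned field}\label{sec:conditioned}

Put $m=k_\nu/\sigma_*^2$ and $\theta=\rho/\sigma_*^2$. We write $\Pp_u$ and $\Ee_u$
for the conditional law and expectation of $Z=X-um$ given $M>u$. Since $m=1$ on
$U$, we have $Z=X-u>0$ there. By the Cameron--Martin formula, $\Pp_u$ has density
proportional to
\begin{equation}\label{eq:density}
 \exp\Bigl\{-\frac u{\sigma_*^2}\int z\,d\nu\Bigr\}\,
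 \mathbf1_{\{z>u(1-m)\text{ on }K\}}
\end{equation}
with respect to the law of $X$. Under $\Pp_u$, the symbol $W(h)$ stands for this
measurable linear functional evaluated at $Z$.

The function \eqref{eq:density} is at most one. Its integral is at least
$ce^{-Cu}$, because $m\geq1$ and $\Pp\{0<X<C\text{ on }K\}>0$ for some $C$. Thus
the density of $\Pp_u$ is at most $Ce^{Cu}$. Jensen's inequality applied to
$\exp\{W(h)^2/(4\|h\|_\cH^2)\}$ now gives
$\Ee_u\{W(h)^2\}\leq Cu\|h\|_\cH^2$ for $u\geq1$.

The function \eqref{eq:density} is also log-concave. By the log-concavity of
Gaussian measures \cite{Prekopa,Borell}, the law of $W(h)$ under $\Pp_u$ has a
log-concave density with respect to $N(0,\|h\|_\cH^2)$. Its variance is therefore
at most $\|h\|_\cH^2$ by \cite{BL}. A log-concave random variable has $L^p$-norm
at most $C_p$ times its $L^1$-norm \cite{Borell}. Altogether, for $p\geq1$ and
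$u\geq1$,
\begin{equation}\label{eq:moments}
\begin{gathered}
 \|W(h)\|_{L^p(\Pp_u)}\leq C_p\Ee_u\{|W(h)|\}\leq C_p'\sqrt u\,\|h\|_\cH,\\
 \|W(h)-\Ee_u\{W(h)\}\|_{L^p(\Pp_u)}\leq C_p\|h\|_\cH .
\end{gathered}
\end{equation}
In particular, $t\mapsto\Ee_u\{|Z(t)|\}$ is continuous and $O(\sqrt u)$ on $K$.

For $e\in C_c^\infty(U)$ put $\Delta^u_e=W(e)+\frac12\|e\|_\cH^2+u\int e\theta$. A
second application of the Cameron--Martin formula gives, for measurable $F\geq0$,
\begin{equation}\label{eq:pregibbs}
 \Ee_u\{F(Z);\,Z-e>0\text{ on }\supp e\}
 =\Ee_u\{F(Z+e)\exp(-\Delta_e^u);\,Z+e>0\text{ on }\supp e\}.
\end{equation}
If $e\geq0$, the condition on the right is void, and Jensen's inequality yields
$\Ee_u\{\Delta^u_{se}\}\geq0$ for $s>0$. Letting $s\to0$, we find
\begin{equation}\label{eq:positive}
 \Ee_u\{W(e)\}+u\int e\theta\geq0,\qquad e\geq0 .
\end{equation}

We shall rescale at lengths which may be larger than $\ell_u$. Given
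$u_n\to\infty$, $t_n\to t_*\in U$ and $r_n\to0$, define
\[
 h_n=u_n\theta(t_n)r_n^\beta,\qquad
 \tau_n=\frac{r_n^{2H}}{h_n^2}=\Bigl(\frac{\ell_{u_n}(t_n)}{r_n}\Bigr)^{2(d+H)},\qquad
 \phi_n(x)=\frac{Z(t_n+r_nx)}{h_n},
\]
where $Z$ is extended by zero outside $K$. For $e\in\cD$ put
$e_n=h_ne((\cdot-t_n)/r_n)$.

\begin{lemma}\label{lem:blowup}
Suppose that $(\tau_n)$ is bounded and that, for some $\eps_n\to0$,
\begin{equation}\label{eq:growth}
 \Ee_{u_n}\{|Z(t)|\}\leq Ch_n+\eps_nu_n|t-t_n|^{\beta+1},\qquad t\in K .
\end{equation}
Then $(\phi_n)$ is tight under $\Pp_{u_n}$, and every limit point $\Phi$ is
nonnegative and tempered. For $e\in\cD$, the variables $\phi_n(0)$ and
$\tau_nW(e_n)$ are bounded in $L^2$, and
$\tau_n\|e_n\|_\cH^2\to\langle\Lambda e,e\rangle$. Along a convergent subsequence,
$(\phi_n,\tau_n\Delta^{u_n}_{e_n})\Rightarrow(\Phi,\Delta_e(\Phi))$.
\end{lemma}

\begin{proof}
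By \eqref{eq:moments} and \eqref{eq:growth}, condition (i) of
Lemma~\ref{lem:compact} holds with
$v_n(x)=\eps_nr_n|x|^{\beta+1}\mathbf1_{\{|x|\leq C/r_n\}}$. A change of variables
gives
\[
 \tau_n\int_KZ\,Ae_n=\langle A_ne,\phi_n\rangle,\qquad
 \tau_n\langle Ae_n,e_n\rangle=\langle A_ne,e\rangle,\qquad
 \tau_nu_n\|e_n\|_1=\frac{\|e\|_1}{\theta(t_n)},
\]
and $\tau_nu_n\int e_n\theta\to\int e$. By A1 and \eqref{eq:moments},
\begin{equation}\label{eq:Werror}
 \|\tau_nW(e_n)-\langle A_ne,\phi_n\rangle\|_{L^p(\Pp_{u_n})}
 \leq C_pu_n^{-1/2}\|e\|_1 .
\end{equation}
Taking the covariance of the variable in A1 with $W(e_n)$, we also get
\[
 \bigl|\|e_n\|_\cH^2-\langle Ae_n,e_n\rangle\bigr|\leq C\|e_n\|_1\|e_n\|_\cH .
\]
Since $\sqrt{\tau_n}\|e_n\|_1=r_n^{d+H}\|e\|_1$, it follows that
$\tau_n\|e_n\|_\cH^2\to\langle\Lambda e,e\rangle$. It also follows that
$\sqrt{\tau_n}\|e_n\|_\cH\leq C\|e\|_+$ for $e$ supported in a ball $B(z,5)$ and
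$n\geq n(z)$. The functional
\[
 \eta_n(e)=\tau_n\Bigl(\Ee_{u_n}\{W(e_n)\}+u_n\int e_n\theta\Bigr)
\]
is positive by \eqref{eq:positive}. Now \eqref{eq:Werror} and the second line of
\eqref{eq:moments} give condition (ii). All assertions follow from
Lemma~\ref{lem:compact} and \eqref{eq:Werror}.
\end{proof}

\begin{lemma}\label{lem:height}
For each compact $U_0\subset U$ we have
$\sup_{t\in U_0}\Ee_u\{Z(t)\}=O(u^{-H/(d+H)})$ as $u\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $u_n^{H/(d+H)}\sup_{U_0}\Ee_{u_n}\{Z\}\to\infty$. Apply
Lemma~\ref{lem:select} to $g_n=u_n^{-1}\Ee_{u_n}\{|Z|\}$ on $K_0=K$, and pass to a
subsequence along which $t_n\to t_*\in U_0$. Choose $r_n$ so that
$h_n=\Ee_{u_n}\{Z(t_n)\}$. Then $r_n\to0$, $\tau_n\to0$ and \eqref{eq:growth}
holds. By Lemma~\ref{lem:blowup}, a further subsequence of $(\phi_n)$ converges to
a tempered field $\Phi\geq0$ with $\Ee\{\Phi(0)\}=1$.

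For $e\in\cD$ and $\eps>0$, identity \eqref{eq:pregibbs} with $F=1$ gives
\[
 \Pp_{u_n}\{\tau_n\Delta_{e_n}^{u_n}<-\eps,\ \phi_n+e>0\text{ on }\supp e\}
 \leq e^{-\eps/\tau_n}\longrightarrow0 .
\]
When $e\geq0$ the second condition can be omitted. Hence, almost surely,
$\Delta_e(\Phi)\geq0$ if either $e\geq0$ or $\Phi+e>0$ on $\supp e$.

We use this for all rational multiples $se$ of a countable dense family of
nonnegative test functions. Letting $s\downarrow0$ shows that
$\eta=\Lambda\Phi+1$ is a nonnegative distribution, hence a measure. Letting
$s\uparrow0$ shows that $\int e\,d\eta=0$ whenever $\supp e\subset\{\Phi>0\}$.
Lemma~\ref{lem:liouville} gives $\Phi=0$, which contradicts $\Ee\{\Phi(0)\}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $u_n\to\infty$, let $t_n$ be a sequence converging to the first of the given
points, and take $r_n=\ell_{u_n}(t_n)$. Then $h_n=r_n^H$, $\tau_n=1$ and
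$\phi_n=\phi_{u_n,t_n}$. Condition \eqref{eq:growth} holds near the limit of
$t_n$ by Lemma~\ref{lem:height}, and on the rest of $K$ because
$\Ee_u\{|Z|\}=O(\sqrt u)$. So Lemma~\ref{lem:blowup} applies, and it applies in
the same way at the other points. Let $\Theta_n$ consist of the other $k-1$ fields
and the overshoot. Pass to a subsequence along which
$(\phi_n,\Theta_n)\Rightarrow(\Phi,\Theta)$.

Let $e\geq0$ equal one on a ball $B$. By \eqref{eq:pregibbs},
\[
 \Pp_{u_n}\{\inf\nolimits_B\phi_n<\eps\}
 \leq\Ee_{u_n}\{\Delta^{u_n}_{\eps e_n}\}\leq C\eps,\qquad 0<\eps\leq1 .
\]
Hence $\Phi>0$ almost surely. If the minimum of $X$ is attained in $t_n+r_nB$,
then $\inf_B\phi_n=\theta(t_n)r_n^d\,u_n(M-u_n)$, and the right side tends to zero
in probability. So, with conditional probability tending to one,
\begin{equation}\label{eq:outside}
 M=\min_{K\setminus(t_n+r_nB)}X .
\end{equation}

Now fix any $e\in\cD$ and an open ball $B\supset\supp e$. Replace $M$ in
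$\Theta_n$ by the right side of \eqref{eq:outside}, which does not change the
limit. For large $n$, any given test functional of $\Theta_n$ is then unaffected
by the shift $Z\mapsto Z+e_n$. Let $O_e$ be the open set of paths $\phi$ with
$\phi>0$ and $\phi-e>0$ on $\supp e$. Let $F(\phi,\Theta)\geq0$ be a test
functional which vanishes for $\phi\notin O_e$. For this $F$ the conditions on
both sides of \eqref{eq:pregibbs} can be dropped. By Lemma~\ref{lem:blowup} and
Fatou's lemma,
\[
 \Ee\{F(\Phi,\Theta)\}\geq\Ee\{F(\Phi+e,\Theta)\exp(-\Delta_e(\Phi))\}.
\]
This inequality between two measures on an open set extends to all measurable
$F\geq0$ which vanish for $\phi\notin O_e$. Apply it with $-e$ in place of $e$ to
the function $F(\phi+e,\Theta)\exp(-\Delta_e(\phi))$. Since
$\Delta_e(\phi-e)+\Delta_{-e}(\phi)=0$, this gives the reverse inequality.

Thus $\Phi$ satisfies \eqref{eq:gibbs}, and it still does so conditionally on any
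event of positive probability determined by $\Theta$. Such conditioning preserves
temperedness. By the uniqueness proved in Section~\ref{sec:unique}, $\Phi$ is a
Ferrari--Spohn field independent of $\Theta$. The same argument applies to each of
the $k$ fields, and the overshoot has limit $\sigma_*^2\xi_1$. Hence all
subsequential limits coincide with the asserted law.
\end{proof}

By Proposition~\ref{prop:bulk}, the Mat\'ern field on a large ball satisfies A1
and A2 for every $d$ and $H$. The preceding proof therefore also gives existence,
which completes the proof of Theorem~\ref{thm:field}.

\subsection{The shape at the minimum}

Fix $e\in C_c^\infty(B_3)$ with $0\leq e\leq1$ and $e=1$ on $B_2$. Fix also a
probability density $\varphi\in C_c(B_1)$. For a path $\phi$ which is positive on
$\overline B_3$, put
\[
 b(\phi)=\min_{\{e>0\}}\phi/e,\qquad \phi^*=\phi-b(\phi)e .
\]
Thus $\phi^*$ is obtained by lowering $\phi$ in the direction $e$ until it touches
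zero. Both maps are continuous.

The field $\Phi^*$ has almost surely exactly one zero, which we call $S$. To see
this we adapt the tie argument of \cite[Section~3.3]{HN}. Let $f\in\cD$ be
supported in $\{e>0\}$. The function $s\mapsto b(\Phi+sf)$ is concave, and it is
not differentiable at $s$ if $f/e$ is nonconstant on the set of minimizers of
$(\Phi+sf)/e$. By Fubini's theorem, for almost every $s$ such a tie has
probability zero. For these $s$, identity \eqref{eq:gibbs} shows that the
corresponding tie for $\Phi$ has probability zero on $\{\Phi-sf>0\}$. Now let
$s\to0$, and use countably many $f$ for which the functions $f/e$ separate points.

For $\zeta\in\R$ and $c>0$, let $f_{\zeta,c}$ be the probability density on
$[0,\infty)$ proportional to $\exp(-\zeta s-cs^2/2)$. It is bounded by
$C(1+|\zeta|)$, locally uniformly in $c$. From now on put
$c=\langle\Lambda e,e\rangle$ and $\zeta=\langle\Lambda e,\Phi^*\rangle+\int e$.
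Define a finite measure $\pi^\circ$ on paths by
\begin{equation}\label{eq:palm}
 \pi^\circ(G)=\Ee\bigl\{f_{\zeta,c}(0)\,\varphi(S)\,G(\Phi^*(S+\cdot))\bigr\}.
\end{equation}
We shall see that $\pi^\circ$ is a probability measure. It is the law of
$\Phi^\circ$.

\begin{proof}[Proof of Theorem~\ref{thm:minimum}]
Suppose first that $g$ is supported in $[0,y_0]$. For $t\in U$ put
\[
 I_u(t)=\ell_u(t)^{-d}\,
 \Ee\Bigl\{\varphi\Bigl(\frac{T-t}{\ell_u(t)}\Bigr)g(u(M-u))\,G(\Psi_u)\Bigm|M>u\Bigr\}.
\]
We claim that, locally uniformly in $t\in U$,
\begin{equation}\label{eq:locallimit}
 \lim_{u\to\infty}I_u(t)=\rho(t)\,\Ee\{g(\sigma_*^2\xi_1)\}\,\pi^\circ(G).
\end{equation}
Let $u_n\to\infty$, $t_n\to t$ and $r_n=\ell_{u_n}(t_n)$. Put
\[
 b_n=b(\phi_n),\qquad Z^*=Z-b_ne_n,\qquad c_n=\|e_n\|_\cH^2,\qquad
 \zeta_n=W(e_n)+u_n\int e_n\theta-c_nb_n .
\]
Gaussian regression on $W(e_n)$ and \eqref{eq:density} show that $\zeta_n$ is a
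function of $Z^*$, and that $b_n$ has conditional density $f_{\zeta_n,c_n}$ given
$Z^*$. Let $Y_n=u_n\min(X-u_n)$, where the minimum is taken over
$K\setminus B(t_n,3r_n)$. This is also a function of $Z^*$. By
Theorem~\ref{thm:local}, Lemma~\ref{lem:blowup} and \eqref{eq:outside},
\[
 (\phi_n^*,\zeta_n,Y_n)\Longrightarrow(\Phi^*,\zeta,Y),\qquad c_n\to c,
\]
where $Y$ is distributed as $\sigma_*^2\xi_1$ and is independent of $\Phi$.
Moreover $(\zeta_n)$ is bounded in $L^2$, since $0\leq b_n\leq\phi_n(0)$. By
Skorokhod's representation we may assume that the convergence is almost sure.

Substitute $b_n=\theta(t_n)r_n^dy$, and let $\Xi_n(y)$ be the value of the
integrand in $I_{u_n}(t_n)$ at the path $X^y=u_nm+Z^*+\theta(t_n)r_n^dy\,e_n$.
Then
\[
 I_{u_n}(t_n)=\theta(t_n)\,
 \Ee\Bigl\{\int_0^\infty\Xi_n(y)\,f_{\zeta_n,c_n}(\theta(t_n)r_n^dy)\,dy\Bigr\}.
\]
In the rescaled coordinates,
\[
 u_n(X^y-u_n)=u_nr_n^H\phi_n^*+ye\quad\text{on }\overline B_3,
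 \qquad u_nr_n^H\to\infty .
\]
This function is at least $y$ on $B_1$, so $\Xi_n(y)=0$ for $y>y_0$.

If $S\in B_2$, then for large $n$ the minimum of the function over
$\overline B_3$ equals $y$. It is attained exactly at the zeros of $\phi_n^*$, and
these converge to $S$. It is the global minimum if $y<Y$, and it is not if $y>Y$.
If $S\notin B_2$, then the function tends to infinity uniformly on $B_1$, while
its minimum is at most $y$. So $\Xi_n(y)=0$ for large $n$. In both cases, for
$y\neq Y$,
\[
 \Xi_n(y)\longrightarrow
 \varphi(S)\,g(y)\,G(\Phi^*(S+\cdot))\,\mathbf1_{\{y<Y\}} .
\]
Here we used that $\ell_{u_n}(T)/r_n\to1$ when $|T-t_n|\leq r_n$. The bound on
$f_{\zeta_n,c_n}$ gives uniform integrability. Since
$\int_0^\infty g(y)\Pp\{Y>y\}dy=\sigma_*^2\Ee\{g(\sigma_*^2\xi_1)\}$ and
$\sigma_*^2\theta=\rho$, the claim \eqref{eq:locallimit} follows.

Multiply \eqref{eq:locallimit} by $p(t)$ and integrate. By uniform continuity,
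\[
 \int p(t)\,\ell_u(t)^{-d}\varphi\Bigl(\frac{s-t}{\ell_u(t)}\Bigr)dt
 \longrightarrow p(s)\qquad\text{uniformly in }s\in K.
\]
This gives the formula of the theorem with $\pi^\circ(G)$ in place of
$\Ee\{G(\Phi^\circ)\}$. Tightness of the overshoot extends it to all bounded
continuous $g$.

It remains to show that $\pi^\circ(1)=1$. Take $g=1$, $G=1$ and a nonzero
nonnegative $p\in C_c^\infty(U)$. Every weak limit point $\mu$ of the conditional
law of $T$ satisfies $\int p\,d\mu=\pi^\circ(1)\int p\,d\nu$. On the other hand,
$p\in\cH$ and $k_\mu=k_\nu$, so
$\int p\,d\mu=\langle p,k_\mu\rangle_\cH=\int p\,d\nu$. Hence $\pi^\circ(1)=1$.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{A four-function inequality}

Inequalities of the following type appear in \cite{CEM}. The proof below is the
usual transport proof of the Pr\'ekopa--Leindler inequality.

\begin{lemma}\label{lem:four}
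Let $P$ be a diagonal $n\times n$ matrix with entries in $[0,1]$, and let
$f_1,\ldots,f_4\geq0$ be Borel functions on $\R^n$ such that
\[
 f_1(x)f_2(y)\leq f_3(x-P(x-y))\,f_4(y+P(x-y)),\qquad x,y\in\R^n .
\]
Then $\int f_1\int f_2\leq\int f_3\int f_4$.
\end{lemma}

\begin{proof}
We may assume that $f_1$ and $f_2$ are bounded and compactly supported, with
positive integrals. Let $n=1$ and $P=p$. Let $x(s)$ and $y(s)$, $0<s<1$, be the
quantile functions of the normalised densities. Almost everywhere,
$f_1(x)x'=\int f_1$ and $f_2(y)y'=\int f_2$. The functions $z=(1-p)x+py$ and
$\tilde z=px+(1-p)y$ are increasing, and $z'\tilde z'\geq x'y'$ by the
arithmetic--geometric mean inequality. By the Cauchy--Schwarz inequality,
\[
 \int f_3\int f_4\geq\int_0^1f_3(z)z'\int_0^1f_4(\tilde z)\tilde z'
 \geq\Bigl(\int_0^1\sqrt{f_1(x)f_2(y)x'y'}\Bigr)^2=\int f_1\int f_2 .
\]
For $n>1$, apply the statement in dimension $n-1$ to the sections with fixed last
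coordinates. The four marginals then satisfy the one-dimensional hypothesis.
\end{proof}

\subsection{The local inverse of the covariance}

\begin{lemma}\label{lem:A1}
Assumption {\rm A1} holds on the interior $U$ of $K$ in each of the following
cases.
\begin{itemize}
\item[(i)] $X$ is stationary on $\R^d$ and $\widehat R=1/a$, where $a>0$ is an
admissible symbol.
\item[(ii)] $0\notin K$, $0<H<1$, and $X$ is the fractional Brownian field with
\[
 R(s,t)=\frac{\kappa^2}{(2\pi)^d}\int_{\R^d}
 (e^{is\cdot\xi}-1)(e^{-it\cdot\xi}-1)\,|\xi|^{-\beta}\,d\xi .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $e\in\cD$ be supported in a compact set $U_0\subset U$. Put $A'=A$ in case (i)
and $A'=\kappa^{-2}\Lambda$ in case (ii), and let $G_e=\int_{\R^d}X\,A'e$. Fourier
inversion shows that $\Cov(G_e,X(t))$ equals $e(t)$ in case (i) and
$e(t)-e(0)=e(t)$ in case (ii). Hence $e\in\cH$, and $W(e)$ is the orthogonal
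projection of $G_e$ onto the Gaussian space of $X|_K$.

Outside $K$ we have $|A'e(y)|\leq C\|e\|_1(1+|y|)^{-d-\beta}$, while
$\Var X(y)\leq C(1+|y|)^{2H}$. Therefore
\[
 \Var\Bigl(W(e)-\int_KX\,A'e\Bigr)
 \leq\Var\Bigl(\int_{\R^d\setminus K}X\,A'e\Bigr)\leq C\|e\|_1^2 .
\]
This proves (i). In case (ii) take
$a(\xi)=\kappa^{-2}|\xi|^\beta(1-\vartheta(\xi))$, where $\vartheta\in\cD$ is even
and equals one near the origin. This symbol is admissible. The operator $A-A'$ is
convolution with a bounded function, so the same bound holds with $A$ in place of
$A'$.
\end{proof}

\end{document}
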